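\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem*{introthm*}{Main Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\vol}{vol}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\m}{{\bf m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ahat}{\widehat{\alpha}}
\renewcommand{\le}{\leqslant}
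\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Hilbert functions of general fat points of arbitrary multiplicities in almost linear degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Alexander-Hirschowitz Theorem, Fat Points, Hilbert Function, Symbolic Powers, Waldschmidt Constant}
\subjclass[2020]{14C20, 13D40, 14N20}

\begin{abstract}
We prove that a general union of fat points in $\PP^N$, $N\ge 3$, with arbitrary multiplicities at most $m$, has the expected Hilbert function in every degree $d\ge Cm(\log 2m)^c$, where $C$ and $c$ depend only on $N$. The same holds on any smooth polarized variety of dimension $N$. This gives the asymptotic theorem of Alexander and Hirschowitz a degree bound that is optimal up to the logarithmic factor. We deduce formulas for initial degrees and regularities, and lower bounds for Waldschmidt constants of general fat points.
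\end{abstract}
\maketitle

\section{Introduction}

Let $P_1,\dots,P_s$ be general points of $\PP^N_\CC$, with ideals $\mathfrak p_i\subset R=\CC[\PP^N]$. The ideal $I_Z=\bigcap\mathfrak p_i^{m_i}$ of the fat point scheme $Z=m_1P_1+\dots+m_sP_s$ consists of the polynomials that vanish to order at least $m_i$ at each $P_i$. The interpolation problem asks for its Hilbert function, and in particular for its initial degree $\alpha(I_Z)$. Counting conditions suggests
\begin{equation}\label{eq.expected}
\HF_{R/I_Z}(d)=\min\left\{\binom{d+N}{N},\ \deg Z\right\},\qquad \deg Z=\sum_{i=1}^s\binom{m_i+N-1}{N}.
\end{equation}
For double points, the Alexander-Hirschowitz Theorem \cite{AH95} lists all exceptions to \eqref{eq.expected}. For higher multiplicities, the same authors proved in \cite{AH00} that for each $m$ there is a degree $d_0(m)$ such that \eqref{eq.expected} holds whenever all $m_i\le m$ and $d\ge d_0(m)$. Two points of multiplicity $m$ impose dependent conditions in degree $2m-2$, so $d_0(m)$ grows at least linearly. The conjectures of Iarrobino \cite{Ia} (see also \cite{Ch}) suggest that this is the true order of growth.

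\begin{conjecture}\label{conj.linear}
There is a constant $C=C(N)$ such that \eqref{eq.expected} holds for all $d\ge C\max m_i$.
\end{conjecture}

The proof in \cite{AH00} is an induction on $m$, and to our knowledge no polynomial bound for $d_0(m)$ is available when $N\ge3$. Explicit bounds are known for small multiplicities, for instance $m=3$ (see \cite{Ch}) and $m=4$ in $\PP^3$ \cite{BB}. In the plane, Ro\'e \cite{Ro} proved \eqref{eq.expected} for $s\ge 4m^2$ points of equal multiplicity $m$.

Much work has instead gone into lower bounds for the Waldschmidt constant $\ahat(I)=\lim\alpha(I^{(k)})/k$. Bisui and Nguy\~{\^e}n \cite{BN} combined such bounds with \cite{AH95} to prove Demailly's Conjecture for second symbolic powers of very general points. Their approach requires control of the Hilbert function, and this was our starting point. Demailly's Conjecture has since been proved by H\`a and Sivakumar \cite{HS}. OpenAI \cite{OA1,OA2} proved Nagata's Conjecture, and showed in every dimension that the Seshadri constant at sufficiently many very general points is maximal; see \cite{It,Te} for expositions and \cite{Ev} for $s=k^N$. These results concern equal multiplicities and do not determine Hilbert functions.

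Our main result is Conjecture \ref{conj.linear} up to a logarithmic factor, on any polarized variety.

\begin{introthm*}[Theorem \ref{thm.main}]
Let $X$ be a smooth complex projective variety of dimension $N\ge3$, let $L$ be an ample line bundle on $X$, and put $c=50N(N+1)$. There is a constant $C=C(X,L)$ such that, for every general union $Z$ of fat points of multiplicities at most $m$, the map
\[
H^0(X,dL)\longrightarrow H^0(Z,dL|_Z)
\]
has maximal rank for all $d\ge Cm(\log 2m)^c$.
\end{introthm*}

On $\PP^N$ this has the following consequences.
\begin{itemize}
\item (Corollary \ref{cor.HF}) If $\deg Z\ge C'm^N(\log 2m)^{cN}$, then \eqref{eq.expected} holds in every degree. For points of comparable multiplicities, a number of points that is a power of $\log m$ is therefore enough to determine $\alpha(I_Z)$ and $\reg(I_Z)$.
\item (Corollary \ref{cor.wald}) For $s\gg0$ general points of comparable multiplicities, $\ahat(I_Z)$ agrees with its upper bound $(\sum m_i^N)^{1/N}$ up to a relative error $\exp(-s^\gamma)$, where $\gamma=\gamma(N)>0$.
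\item (Corollary \ref{cor.froberg}) Powers of general linear forms with exponents at least $e\gg0$ have the Hilbert function predicted by Fr\"oberg up to degree $e+e/(\log e)^{c+1}$.
\end{itemize}

We now describe the strategy. Approximate interpolation is easy, and the difficulty is to remove the error exactly. We do this on $C\times\PP^{N-1}$, where $C$ is a curve. If the degree on the fibers is $M$, the error is an integer valued function on the lattice simplex of size $M$. Degenerating a point lets us sort this function along lines, and each node acquired by $C$ lets us add, and later subtract, a rounded affine function. Theorem \ref{thm.sorting} shows that a polylogarithmic number of these operations removes any error of sum zero.

This argument needs points of multiplicity \emph{at least} $M$. Those of multiplicity greater than $M+1$ impose dependent conditions on such a space. We therefore start with a larger fiber and cut it repeatedly in half. The excess conditions of a point pass to the other half, where they become part of the error, and a single point placed between the halves makes both counts exact (Proposition \ref{prop.large}). This is what allows all the multiplicities to be different.

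Several tools come from earlier work. Cutting sets of monomials is Dumnicki's method \cite{Du}, which is related to the degenerations of Ciliberto and Miranda \cite{CM}. The use of complete intersection flags and compressions follows \cite{OA2,It}. The idea that a curve acquiring a node supplies a real shearing parameter is the key to \cite{OA1}. Alternating sorts with shears is familiar from algorithms for sorting on a mesh \cite{SS}. Bounded multiplicities are handled by \cite{AH00}.

Section \ref{sec.prelim} contains the basic degenerations. Section \ref{sec.sort} proves the combinatorial theorem, and Section \ref{sec.curve} applies it to interpolation over a curve. In Section \ref{sec.simplex} we reduce a simplex of monomials to that situation. Section \ref{sec.main} proves the Main Result and its corollaries.

\section{Preliminaries}\label{sec.prelim}

In this section we fix notation and prove four lemmas on spaces of monomials. We work over $\CC$, and $N=n+1\ge3$. Put $\nu(\mu)=\binom{\mu+n}{N}$. For a list $\m=(m_1,\dots,m_s)$ of multiplicities, let $\deg\m=\sum\nu(m_i)$. Constants implied by $O(\cdot)$ and $\asymp$ never depend on the degree or on the multiplicities.

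\begin{definition}
Let $V$ be a finite dimensional space of holomorphic functions, or of sections of a line bundle, on a connected complex manifold of dimension $N$. Vanishing to orders $m_1,\dots,m_s$ at $s$ distinct points imposes $\deg\m$ linear conditions on $V$, whose rank is largest for general points. We say that $\m$ \emph{kills} $V$ if this largest rank is $\dim V$, and that $\m$ is \emph{independent} on $V$ if it is $\deg\m$.
\end{definition}

The largest rank is unchanged by restriction to an open set, by a change of coordinates, and by multiplication by a nonzero function. It cannot increase when a basis of $V$ varies and converges to a basis of another space. We say that $V$ \emph{degenerates} to $W$ if $W$ is obtained by finitely many such steps. A list that kills $W$ then kills $V$. For example, rescaling local coordinates degenerates $V$ to the span of its initial monomials for a monomial order.

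For a finite set $A\subset\ZZ^N$, let $V_A$ be the span of the Laurent monomials with exponents in $A$. We apply the words above to $A$ when they hold for $V_A$. To \emph{compress} $A$ in a coordinate direction is to replace its intersection with each line in that direction by the segment $\{0,1,\dots,r-1\}$ of the same size. Compression preserves inclusions. A \emph{down-set} is a subset of $\NN^r$ closed under decreasing a coordinate. Compressing once in each direction produces a down-set.

\begin{lemma}\label{lem.moves}
Let $A\subset\ZZ^N$ be finite.
\begin{enumerate}[label=(\roman*)]
\item $A$ degenerates to its compressions and to its images under affine automorphisms of $\ZZ^N$.
\item Let $\phi=\max\phi_i$, where $\phi_i(a)=\xi_i\cdot a+\gamma_i$. Suppose that the sets $A_i=\{a\in A:\phi(a)=\phi_i(a)\}$ are disjoint. If $\m_i$ kills (is independent on) $A_i$ for each $i$, then $\bigcup\m_i$ kills (is independent on) $A$.
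\item $N!$ points of multiplicity $\mu$ kill, and are independent on, a box of $\mu\times(\mu+1)\times\dots\times(\mu+n)$ lattice points.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Automorphisms are monomial changes of coordinates followed by multiplication by a monomial. The span of $r$ powers of a variable has vanishing orders $0,\dots,r-1$ at $1$. Rescaling this variable around $1$ gives the compression.

(ii) Write elements of $V_A$ as $f=\sum c_a\tau^{\phi(a)}x^a$ with $\tau>0$. As $\tau\to0$,
\begin{equation}\label{eq.cut}
\tau^{-\gamma_i}f(\tau^{-\xi_i}x)\longrightarrow\sum_{a\in A_i}c_ax^a .
\end{equation}
If the points of $\m_i$ are placed at $\tau^{-\xi_i}$ times general points, the matrix of conditions tends to a block diagonal matrix.

(iii) Let $S_r=\{j\in\NN^{r+1}:j_0+\dots+j_r=\mu-1\}$. Hyperplanes cut $S_r\times\{0,\dots,\mu+r-1\}$ into the pieces $\sum_{l<i}(j_l+1)\le u<\sum_{l\le i}(j_l+1)$, $0\le i\le r$, and each piece is equivalent to $S_{r+1}$. By induction, successive hyperplane cuts divide the box into $N!$ copies of $S_N$. This is the set of monomials of degree less than $\mu$, so (ii) applies.
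\end{proof}

\begin{lemma}\label{lem.approx}
There is a constant $C=C(N)$ with the following property. Let all entries of $\m$ be at most $m$, let $\rho\ge\log 2m$ be a large integer, and let $\Pi\subset\RR^N$ be a convex body containing a cube of side $\rho^2m$. Then $\m$ is independent on $\Pi\cap\ZZ^N$ if $\deg\m\le(1-C/\rho)\vol\Pi$, and kills it if $\deg\m\ge(1+C/\rho)\vol\Pi$.
\end{lemma}

\begin{proof}
Tile $\ZZ^N$ by cubes of side $\rho m$, and put $v=\vol\Pi/(\rho m)^N\ge\rho^3$. The number of cubes inside $\Pi$ and the number meeting $\Pi$ are both $(1+O(1/\rho))v$. Round the multiplicities up (for independence) or down (for killing) to $O(\rho\log2m)=O(\rho^2)$ values, changing each $\nu(m_i)$ by a factor $1+O(1/\rho)$.

Pack or cover a cube by the boxes of Lemma \ref{lem.moves}(iii). We see that points of one multiplicity are independent on the cube if their degree is at most $(1-O(1/\rho))(\rho m)^N$, and kill it if their degree is at least $(1+O(1/\rho))(\rho m)^N$. Now give each cube points of a single multiplicity and apply Lemma \ref{lem.moves}(ii). At most one cube is wasted for each value, hence $O(v/\rho)$ cubes in all.
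\end{proof}

\begin{lemma}\label{lem.remove}
Let $u$ be a coordinate on $\ZZ^N$ or its negative, and let $a\le b$. Suppose that $\m'$ kills $A\cap\{u<a\}$ and is independent on $A\cap\{u\le b\}$. Then there is a set $A'$ with
\[
A\cap\{u>b\}\subset A'\subset A\cap\{u\ge a\},\qquad |A'|=|A|-\deg\m',
\]
such that $\m'\cup\m''$ kills $A$ whenever $\m''$ kills $A'$.
\end{lemma}

\begin{proof}
Impose $\m'$ at general points. Let $A'$ be the set of leading exponents of the remaining subspace, for an order that first compares $u$. By the first hypothesis no leading exponent has $u<a$. By the second, each monomial with $u>b$ can be completed to an element of the subspace by terms with $u\le b$.
\end{proof}

Let $V$ be a finite dimensional space of $r$-tuples of Laurent polynomials. A \emph{base} of $V$ is a tuple $(B_1,\dots,B_r)$ of sets of exponents such that the corresponding coefficients form a basis of $V^*$.

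\begin{lemma}\label{lem.split}
Suppose that $V$ has a base with $|B_i|=\deg\m_i$ for all $i$. Then it has a base $(A_i)$ of the same sizes with the following property. If $\m_i$ kills $A_i$ for all $i$, then $0$ is the only element of $V$ whose $i$-th component satisfies the conditions $\m_i$ at general points for every $i$.
\end{lemma}

\begin{proof}
Choose $\xi_1,\dots,\xi_r\in\RR^N$ whose $rN$ coordinates are linearly independent over $\QQ$, and give the exponent $a$ in the $i$-th component the weight $\xi_i\cdot a$. We claim that only one base of the given sizes has least total weight.

By Edmonds' matroid intersection theorem \cite{Ed}, the section of the base polytope of a matroid obtained by prescribing these sizes has integral vertices. By linear programming duality, there are constants $\gamma_i$ such that our minimizers have least weight among \emph{all} bases for the weights $\xi_i\cdot a+\gamma_i$. Two bases of least weight in a matroid have the same multiset of weights. So if $B\ne B'$ are minimizers, there is a weight preserving bijection $B\setminus B'\to B'\setminus B$. View it as a directed graph on $\{1,\dots,r\}$. In-degrees equal out-degrees, so the graph has a simple cycle. Summing along it gives $\sum\xi_i\cdot(a_i-a_i')=0$ with all $a_i\neq a_i'$, which is impossible.

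Let $(A_i)$ be the minimizer, and place the points of $\m_i$ at $\tau^{\xi_i}$ times general points. In the Cauchy-Binet expansion of the determinant of the conditions, $(A_i)$ gives the only term of least order in $\tau$, and this term is nonzero.
\end{proof}

\section{Sorting Functions on a Simplex}\label{sec.sort}

In this section we prove the combinatorial statement that removes errors. Let
\[
J=J_M=\{j=(j_0,\dots,j_n)\in\NN^N:\ j_0+\dots+j_n=M\}.
\]
We identify $J$ with a subset of $\NN^n$ by omitting $j_0$, and write $|j|=j_1+\dots+j_n$. An \emph{$(l,l')$-line} is a subset of $J$ obtained by fixing all coordinates other than $j_l,j_{l'}$. A \emph{sort} of a function on $J$ rearranges its values on every $(l,l')$-line so that they are nondecreasing in $j_{l'}$, for one ordered pair $(l,l')$. Sorts preserve inequalities between functions and commute with adding constants. They can be used to compress the superlevel sets, or the sublevel sets, in any of the $n$ directions.

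A \emph{step function} is a function $\lceil\ell\rceil$, where $\ell$ is real affine and takes no integer value on $J$. After a small shift of $\ell$, every floor or ceiling of an affine function is of this form. The \emph{slope} of a function is the largest difference of its values at neighboring points of a line.

\begin{theorem}\label{thm.sorting}
Let $M$ be large in terms of $N$, and let $E\ge2$. Let $e:J\to\ZZ$ have sum zero and satisfy $|e|\le E$. Then $e$ can be turned into $0$ by $O(\log E+(\log M)^n)$ operations, each a sort or the addition of a function. The added functions are $\psi_1,-\psi_1,\dots,\psi_G,-\psi_G$ in some order, where the $\psi_i$ are step functions of slope $O(1+E/M)$.
\end{theorem}

\begin{proof}
The allowed operations are symmetric under $e\mapsto-e$. We write $\delta,\delta_r$ for positive constants depending only on $N$.

\smallskip
\noindent\textsf{Step 1: Making $e$ bounded.} Suppose that, after adding a constant, $0\le e\le T$. We show that $O(1)$ operations reduce $\max e-\min e$ to at most $(1-\delta)T+O(1)$. We may compute with real affine functions in place of step functions, since rounding changes the result by $O(1)$. Adding a function that is nondecreasing in $j_{l'}$ along the $(l,l')$-lines, sorting, and subtracting it again fixes constant functions. It therefore preserves any constant bounds for $e$ on a line.

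By symmetry, assume that $e\le T/2$ on at least half of $J$. Compress this set to a down-set. It then contains a point with $j_1,\dots,j_n\ge\delta_0M$. This gives the case $r=0$ of the assertion
\begin{equation}\label{eq.low}
e\le(1-\delta_r)T\quad\text{on}\quad\{j_{r+1}+\dots+j_n\le\delta_rM\}.
\end{equation}
Assume \eqref{eq.low} for some $r<n$, and put $B=\delta_rT$ and $\theta=B/(2M)$. On the $(r,r+1)$-lines, sort $e$ to be nonincreasing in $j_{r+1}$, add $\theta j_{r+1}$, sort in the opposite direction, and subtract $\theta j_{r+1}$.

Consider a line with $j_{r+2}+\dots+j_n\le\delta_rM/2$. If $e\le T-B$ on all of it, this remains true. Otherwise, after the first sort, $e\le T-B$ at its last $a$ points, where $a\ge\delta_rM/2$. After the second sort, the value at $j_{r+1}=p$ is at most $T-B/2$ for $p<a$, and at most $T+\theta(p-a)$ for $p\ge a$. So the final values on this line are at most $T-\min(B/2,\theta a)$. This proves \eqref{eq.low} for $r+1$, with $\delta_{r+1}=\delta_r^2/4$.

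The case $r=n$ is the desired reduction. After $O(\log E)$ repetitions we have $|e|\le E_0$ for an integer $E_0=E_0(N)$.

\smallskip
\noindent\textsf{Step 2: Reshaping a box.} Suppose that $e>0$ on a box $\prod_{l=1}^n[0,b_l)$, where the $b_l\le M/n$ are powers of $2$ with product $b^n$, and $b$ is a power of $2$. We show that $O(1)$ operations permute the values of $e$ so that $e>0$ on $[0,b)^n$.

Choose $b_l>b>b_{l'}$, and put $k=\min(b_l/b,\,b/b_{l'})$ and
\[
\psi=\left\lfloor\frac{j_{l'}-b_{l'}j_l}{kb_{l'}}\right\rfloor .
\]
Add $2E_0$ copies of $\psi$, sort the $(0,l')$-lines to be nondecreasing in $j_{l'}$, and subtract these copies. The effect is to sort $e$ within each segment on which $\psi$ is constant. On a line meeting the box, the first segment is $[0,ib_{l'})$, where $1\le i\le k$ and $i\equiv j_l\pmod k$. Its last $b_{l'}$ values are now positive. After compressing $\{e>0\}$ in direction $l$, we have $e>0$ on the box in which $b_l,b_{l'}$ are replaced by $b_l/k,\,kb_{l'}$. One more side now equals $b$, so $n$ such steps suffice.

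\smallskip
\noindent\textsf{Step 3: Cancellation.} Let $S=\sum|e|>0$. Each of the sets $\{e>0\}$ and $\{e<0\}$ has at least $S/(2E_0)$ elements. At most $O(v(\log M)^{n-1})$ points of $J$ satisfy $\prod_{l\ge1}(j_l+1)\le v$. Hence a down-set with at least $S/(2E_0)$ elements contains a box at the origin with at least $\delta S/(\log M)^{n-1}$ points. Shrinking this box, and decreasing $\delta$, we obtain a box as in Step 2 in which $b\ge1$ depends only on $S$ and $M$, and $b^n\ge\delta S/(\log M)^{n-1}$.

Let $\psi$ be the indicator function of $H=\{|j|<b\}$. It is a step function. Permute the values so that $e>0$ on $H$, and subtract $\psi$. Then permute them so that $e<0$ on $H$, and add $\psi$. This keeps $|e|\le E_0$ and lowers $S$ by $2|H|\ge2b^n/n!$. Since initially $S=O(M^n)$, we reach $0$ after $O((\log M)^n)$ repetitions.
\end{proof}

\section{Exact Interpolation over a Curve}\label{sec.curve}

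In this section we realize the operations of Section \ref{sec.sort} by degenerations. Here and in Section \ref{sec.simplex}, $d$ is sufficiently large, and
\begin{equation}\label{eq.param}
\omega=\lceil\log d\rceil,\qquad\kappa=2\omega^N,\qquad K=\text{the power of $2$ in }[\kappa^{12},2\kappa^{12}),\qquad\eps=K^{-N-1}.
\end{equation}

Put $\kappa'=2\kappa+1$, and give $x,z$ the weights $\kappa,\kappa'$. Consider the irreducible family of plane curves
\[
C:\quad P(x,z)=z^\kappa-x^{\kappa'}+(\text{terms of smaller weight})=0 .
\]
Each has one place $\infty$ at infinity. The monomials $x^iz^h$ with $h<\kappa$ form a basis of its coordinate ring $\Gamma$, and their pole orders at $\infty$ are their weights, which are distinct. Let $\Gamma_{<\lambda}$ be the space of functions of pole order less than $\lambda$, and put $g=(\kappa-1)(\kappa'-1)/2<\kappa^2$. Then $\dim\Gamma_{<\lambda+g}=\lambda$ for integers $\lambda\ge g$. We take $C$ general, meaning that it satisfies the finitely many nonempty open conditions found in the proof of Proposition \ref{prop.small}.

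\begin{definition}
Let $F\subset\NN^n$ be finite. A space $U=\bigoplus_{j\in F}y^jW_j$ of functions on $C\times\CC^n$ \emph{has length $\Lambda$ up to $\eta$} if $\Gamma_{<(1-\eta)\Lambda}\subset W_j\subset\Gamma_{<(1+\eta)\Lambda}$ for all $j\in F$.
\end{definition}

For a down-set $F$ put $\nu_F(\mu)=\sum_{j\in F}\max(\mu-|j|,0)$. This is the number of conditions that a point of multiplicity $\mu$ imposes on germs $\sum_{j\in F}y^jf_j$. Indeed, this is clear at $y=0$, and the span of the $y^j$ is invariant under translations.

\begin{lemma}\label{lem.wronski}
Let $W\subset\Gamma$ have pole orders $e_1>\dots>e_w$, and let $a<w$. For general $q\in C$, the subspace vanishing to order $a$ at $q$ has codimension $a$. As $q\to\infty$, it tends to $W\cap\Gamma_{<e_{a+1}+1}$.
\end{lemma}

\begin{proof}
Take a basis $f_r=t^{-e_r}(1+O(t))$, where $t$ is a parameter at $\infty$. Applying $(t\,d/dt)^i$ for $i<a$, the conditions on $\sum c_rf_r$ read $\sum_rc_rt^{-e_r}((-e_r)^i+O(t))=0$. By the Vandermonde determinant, they express the numbers $c_rt^{-e_r}$ with $r\le a$ as bounded combinations of the others. So $c_1,\dots,c_a\to0$.
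\end{proof}

\begin{lemma}\label{lem.nodal}
Given distinct numbers $p_i,q_i$, $1\le i\le\kappa/2$, the family contains a curve $C_0=\{P_0=0\}$ parametrized by polynomials $x(t),z(t)$ of degrees $\kappa,\kappa'$, whose singularities are $g$ nodes, and in which each $p_i$ is glued to $q_i$.
\end{lemma}

\begin{proof}
Take $x=\prod(t-p_i)(t-q_i)$, and take $z$ general among the monic polynomials of degree $\kappa'$ with $z(p_i)=z(q_i)$. The degrees are coprime, so the parametrization is birational and its image lies in the family. Apart from the imposed equalities, the values and derivatives of $z$ at any three points can be chosen freely. Hence $z'\ne0$ at the zeros of $x'$. Pairs and triples of points in a fiber of $x$ form families of dimension one. A tangency at a pair, or a coincidence at a triple, is always at least one condition on $z$, and is two conditions with finitely many exceptions. So neither occurs, and all singularities are nodes. Their number is $\dim\CC[t]/\Gamma=g$.
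\end{proof}

\begin{lemma}\label{lem.neck}
Choose coordinates at a node of $C_0$ in which $P_0=uv$. Let $f_\tau$ be polynomials of bounded degree that converge, along a sequence $\tau\to0^+$, to a polynomial $f_0$ not vanishing identically on $C_0$. Suppose that on the curve $P_0=\tau$ the function $f_\tau$ vanishes to order at least $o_l$ at $(u,v)=(\tau^{\sigma_l},\tau^{1-\sigma_l})$, for distinct $\sigma_l\in(0,1)$. Then $f_0$ vanishes at the node to order at least $\sum\sigma_lo_l$ on the branch $u=0$, and at least $\sum(1-\sigma_l)o_l$ on the branch $v=0$.
\end{lemma}

\begin{proof}
Let $a$ be the order on $v=0$, and fix a small $r>0$. The means of $\log|f_\tau(u,\tau/u)|$ on the circles $|u|=r$ and $|u|=\tau/r$ stay bounded, and the winding number on the first circle is $a$. By Jensen's formula the difference of the means is $a\log(r^2/\tau)-\sum\log(r|u|/\tau)$, where the sum is over the zeros in the annulus. Dividing by $\log(1/\tau)$ gives $a\ge\sum(1-\sigma_l)o_l$. The other branch is symmetric.
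\end{proof}

\begin{proposition}\label{prop.small}
Let $M\ge\omega$ and $\kappa^4M\le\Lambda\le d^{N+1}$. Let $U=\bigoplus_{j\in J}y^jW_j$, with $J=J_M$, have length $\Lambda$ up to $\kappa^{-4}$. If $M\le m_i\le2M$ for all $i$ and $\sum\nu_J(m_i)=\dim U$, then $\m$ kills $U$.
\end{proposition}

\begin{proof}
View $U$ as a space of sections on $C\times\PP^n$, with homogeneous coordinates $y_0,\dots,y_n$. Put $\delta_i=m_i-M$. If the $i$-th point lies over $q\in C$ at the $l$-th coordinate point of $\PP^n$, it requires the coefficient of $y^j$ to vanish to order
\begin{equation}\label{eq.vertex}
j_l+\delta_i
\end{equation}
at $q$. The sum of these orders over $J$ is $\nu_J(m_i)$. In particular the number of points is $s\asymp\Lambda/M\ge\kappa^4$. Label the points by $l=0,\dots,n$ as evenly as possible. A point with label $l$ will always be placed at the $l$-th coordinate point.

\smallskip
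\noindent\textsf{Step 1: Passing to complete series.} Use $\lceil2\kappa^{-4}\Lambda/M\rceil+1$ points of each label, over general points of $C$, and send them to $\infty$ one at a time. By Lemma \ref{lem.wronski}, this removes at least $2\kappa^{-4}\Lambda+1$ of the highest pole orders from each $W_j$. So $W_j$ becomes $\Gamma_{<\lambda(j)+g}$, with $\lambda=\Lambda+O(\kappa^{-4}\Lambda)$.

At any stage, let $\lambda_0$ denote the sum of the functions \eqref{eq.vertex} over the points not yet used. Thus $\lambda_0=\sum\theta_lj_l+\text{const}$, where $\theta_l$ is the number of unused points with label $l$. At present $\lambda=\lambda_0+e$, where $e$ has sum zero and $|e|=O(\kappa^{-4}\Lambda)$.

For fixed $d$ there are finitely many possibilities for $M$, $\lambda$ and the remaining list. For each, killing is an open condition on $C$. So it is enough to verify it for one curve, which may depend on these data.

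Apply Theorem \ref{thm.sorting} to $e$. It uses $O(\omega^n)\le\kappa/2$ operations, with step functions $\psi_1,\dots,\psi_G$ of slope at most $b$, where $b=O(\kappa^{-4}s)$ is an integer. Put $\psi_i=0$ for $G<i\le g$.

\smallskip
\noindent\textsf{Step 2: Creating the step functions.} Take $C_0$ as in Lemma \ref{lem.nodal} with general $p_i,q_i$, and denote the branches of its other nodes also by $p_i,q_i$. On the curve $P_0=\tau$, put one point of each label near each node, as in Lemma \ref{lem.neck}. The orders $o_l=j_l+\delta_{(l)}$ of the $N$ points at a node form a basis of the affine functions on $J$, and their sum is a constant $o$. At the $i$-th node we can therefore choose distinct $\sigma_l\in(0,1)$ such that $\sum\sigma_lo_l$ takes no integer value and $\psi_i'=\lceil\sum\sigma_lo_l\rceil$ differs from $\psi_i$ by an integral affine function.

Let $\tau\to0$, and take a limit of the subspaces satisfying these conditions. By Lemma \ref{lem.neck}, in this limit the coefficient of $y^j$ is a polynomial in $t$ of degree less than $\lambda(j)+g$ that vanishes to order $\psi'_i(j)$ at $p_i$ and to order $o+1-\psi'_i(j)$ at $q_i$.

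Consider spaces $\bigoplus_jy^jH^0(\PP^1,\mathcal O(D_j))$. An integral affine function of $j$ can be moved from the coefficient of one point in $D_j$ to that of any other, by multiplying the $y_l$ and the whole space by rational functions of $t$. After doing this and changing the coordinate on $\PP^1$, we find that it suffices for the unused points to kill the space with
\begin{equation}\label{eq.state}
D_j=(\lambda_0(j)-1)[\infty]+e(j)[0]+\sum_i\chi_i(j)[t_i].
\end{equation}
Here the $t_i$ are general, and the $\chi_i$ are the at most $\kappa$ functions $\pm\psi_1,\dots,\pm\psi_G$. Each $\theta_l$ is still $(1/N-o(1))s$.

\smallskip
\noindent\textsf{Step 3: Carrying out the operations.} Using a point with label $l$ over a general point of $\PP^1$ preserves the form \eqref{eq.state} and lowers $\theta_l$ by one. Letting $t_i\to0$ adds $\chi_i$ to $e$ and removes it from the list. It remains to realize the sort of the $(l,l')$-lines.

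Put $h=\prod(t-t_i)^b$, and use points with label $l$ until $\theta_{l'}-\theta_l\ge\deg h$. This lowers the least of the numbers $\theta_0,\dots,\theta_n$ by at most $\kappa b$. The substitution $y_l\mapsto y_l+Th(t)y_{l'}$, for $T\in\CC$, now preserves the conditions defined by \eqref{eq.state} at every point other than $0$.

Near $0$, replace $y_{l'}$ by $hy_{l'}$. This does not alter the conditions at $0$, and the substitution becomes constant. The conditions say that the coefficient of $t^r$ lies in the span of the $y^j$ with $e(j)\ge-r$. On the monomials of an $(l,l')$-line, the substitution is the exponential of $T$ times a single nilpotent Jordan block. As $T\to\infty$, every subspace therefore tends to the unique invariant subspace of its dimension, which is spanned by the monomials with the largest $j_{l'}$. So our space degenerates to a subspace of the space \eqref{eq.state} with $e$ sorted.

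All the sorts together lower the least $\theta_l$ by at most $\kappa^2b=o(s)$, so we do not run out of points. At the end $e=0$ and no $\chi_i$ remains. The coefficient of $y^j$ is then a polynomial of degree less than $\lambda_0(j)$, on which the unused points impose $\lambda_0(j)$ zeros.
\end{proof}

\begin{proposition}\label{prop.large}
Let $M\ge\eps^{-4}$, $(1-\eps)KM\le D\le KM$ and $K^2M\le\Lambda\le d^{N+1}$. Let $U=\bigoplus_{j\in J_D}y^jW_j$ have length $\Lambda$ up to $O(\kappa^{-5})$. If $M\le m_i\le(1+\eps)M$ for all $i$ and $\deg\m=\dim U$, then $\m$ kills $U$.
\end{proposition}

\begin{proof}
\noindent\textsf{Step 1: Halving the fiber.} For $0\le l\le n$ put
\[
F(D,l)=\{j\in\NN^n:\ 2(j_1+\dots+j_l)+j_{l+1}+\dots+j_n\le D\}.
\]
A line of $F=F(D,l-1)$ in direction $l$ has the form $0\le j_l\le T$, where $T$ is an affine function of the other coordinates. Split $F$ into $F'=\{2j_l\le T\}$ and $F''=\{2j_l>T\}$. Then $F'=F(D,l)$, and the symmetry $j_l\mapsto T-j_l$ of $F$ takes $F''$ to $F(D-1,l)$. We always view $F''$ as a down-set in this way.

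Since $F(D,0)=J_D$ and $F(D,n)=J_{\lfloor D/2\rfloor}$, after $n\log_2K$ rounds of halving we reach simplices $J_{M'}$ with $D/K-N\le M'\le D/K$. In particular $(1-2\eps)M\le M'\le M$. Every set that occurs on the way contains $\{|j|\le(1-2\eps)M\}$, and the two halves of a set have sizes in ratio $1+o(1)$.

Suppose that we have a space $U$ over $F$ and a list $\m$ with $\dim U=\sum\nu_F(m_i)$, as we do at the start. We will split $\m$ and construct spaces over $F'$ and $F''$ with the same property, in such a way that killing both implies killing $U$. Write $U=U_{F'}\oplus U_{F''}$.

\smallskip
\noindent\textsf{Step 2: The limits of the conditions.} Choose an affine function $v$ with algebraically independent coefficients, negative on $F'$ and positive on $F''$, and let $\xi$ be its gradient. Put $\phi=\max(0,v)$, write elements of $U$ as $\sum\tau^{\phi(j)}y^jf_j$, and let $\tau\to0$. The points will lie over distinct general points of $C$. We use three kinds of positions for a point of multiplicity $\mu$ over $q$.

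\emph{A point in $F'$} is placed at $(q,y)$ with $y$ general. Its conditions are
\[
\sum_{j\in F}\tau^{\phi(j)}y^j\,p(j)\,f_j^{(a)}(q)=0\qquad\text{for all $a\ge0$ and all polynomials $p$ with }\deg p<\mu-a .
\]
In the limit they say, first, that $\sum_{F'}y^jf_j$ vanishes to order $\mu$ at $(q,y)$. The remaining limits come from polynomials $p$ that vanish on $F'$. Such a $p$ gives $f^{(a)}_j(q)=0$, where $j\in F''$ has the least value of $v$ among the points with $p(j)\ne0$. For each $j$, the values of $a$ obtained form an initial segment. So the remaining conditions prescribe a vanishing order at $q$ for each $f_j$ with $j\in F''$. These orders add up to $\nu_F(\mu)-\nu_{F'}(\mu)$. Each is at most $4\eps M$, because a nonzero polynomial vanishing on $F'$ has degree at least $(1-2\eps)M$.

\emph{A point in $F''$} is placed at $(q,\tau^{-\xi}y)$. The same description holds with $F'$ and $F''$ exchanged.

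\emph{An intermediate point} has $y_i=0$ for $i\ne l$ and $y_l=\tau^{-\sigma\xi_l}$, with $0<\sigma<1$. Its conditions separate along the lines in direction $l$. Consider a line whose other coordinates have sum $r$, and order its points by increasing $\phi-\sigma v$, assuming there is no tie. The same computation in one variable shows that the limit conditions require $f_j$ to vanish at $q$ to orders $\mu-r,\mu-r-1,\dots$ in this order, negative orders being read as $0$. The total is $\nu_F(\mu)$. The share of $F'$ is $\nu_{F'}(\mu)$ for $\sigma$ near $0$, and $\nu_F(\mu)-\nu_{F''}(\mu)$ for $\sigma$ near $1$. By the choice of $v$, as $\sigma$ increases the orderings change by one adjacent transposition at a time. So the share of $F'$ takes every integer value between these two.

\smallskip
\noindent\textsf{Step 3: The exact count.} Move the points from $F'$ to $F''$ one at a time, through the intermediate positions. The number of limit conditions on $U_{F'}$ takes every integer value between $\sum\nu_{F'}(m_i)$ and $\dim U-\sum\nu_{F''}(m_i)$. The first number is $(1-o(1))\dim U$ and the second is $o(\dim U)$, whereas $\dim U_{F'}=(\frac12+o(1))\dim U$. So we can stop when there are exactly $\dim U_{F'}$ conditions on $U_{F'}$, and hence exactly $\dim U_{F''}$ on $U_{F''}$. At most one point is intermediate.

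It is now enough to show, separately for the two halves, that the limit conditions have no nonzero solution for general positions. The conditions on $U_{F'}$ consist of the general fat points in $F'$, and of vanishing orders for the $f_j$ at other general points of $C$. Send the latter to $\infty$ one at a time, using Lemma \ref{lem.wronski}. We obtain a space over $F'$ whose dimension is the sum of $\nu_{F'}(m_i)$ over the points in $F'$, and it suffices that these points kill it. Treat $F''$ in the same way.

There are $O(K^n\Lambda/M)$ points altogether. Thus one halving removes $O(\eps K^n\Lambda+M)=O(\Lambda/K^2)$ of the highest pole orders from each $W_j$. Throughout the $n\log_2K$ rounds, all spaces therefore have length $\Lambda$ up to $\kappa^{-4}$. Proposition \ref{prop.small} applies to each of the final simplices.
\end{proof}

\section{Reduction from a Simplex to a Curve}\label{sec.simplex}

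In this section we prove exact interpolation for a simplex of monomials, provided that small multiplicities do not account for most of the conditions. We keep the notation \eqref{eq.param}, and put $m=\lfloor\eps^4d\rfloor$ and $\beta=\eps/\omega^2$. Points of $\RR^N$ are sometimes written $(u,a)\in\RR\times\RR^n$, and a line in the $u$-direction is called a \emph{row}.

\begin{definition}
Let $Q\subset\RR^N$ be a fixed lattice polytope and let $t\asymp d$. A set $A\subset\ZZ^N$ \emph{fills} $tQ$ if it lies within distance $O(1)$ of $tQ$ and, among the lattice points of $tQ$ farther than some constant from the boundary, only $O(m)$ on any line are missing from $A$.

A pair $(A,\m)$ is \emph{admissible} for $tQ$ if $A$ fills $tQ$, $\deg\m=|A|$, all $m_i\le m$, and $\m$ has a \emph{marked} sublist of degree $\asymp\beta d^N$ whose entries lie in $[M,(1+\eps)M]$ for some integer $M\ge\eps^{-4}$.
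\end{definition}

\begin{lemma}\label{lem.cut}
Fix a regular subdivision of $Q$ into lattice polytopes $Q_1,\dots,Q_r$, and let $(A,\m)$ be admissible for $tQ$. Then there are admissible pairs $(A_i,\m_i)$ for $tQ_i$ such that $\m$ kills $A$ whenever each $\m_i$ kills $A_i$.
\end{lemma}

\begin{proof}
Let $\phi=\max\phi_i$ define the subdivision of $tQ$, with fixed rational gradients $\xi_i$. Change the constant terms slightly so that no two $\phi_i$ agree at a lattice point. Let $A_i^\circ$ be the part of $A$ on which $\phi=\phi_i$. Choose a spanning tree in the graph whose edges are the pairs of cells with a common facet.

\smallskip
\noindent\textsf{Step 1: Distributing the points.} Set aside the $2r(r-1)$ largest entries of $\m$, as a packet of $2r$ points for each edge. Let $\nu_0$ be the least value of $\nu$ on them. Give each cell about a $1/(2r)$ share, by degree, of the marked points; these will be its marked points. Distribute the other points so that each cell $i<r$ receives degree within $\nu_0$ of $|A^\circ_i|$ minus half the degree of the adjacent packets.

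On a tree there is a unique way to divide the degree of each packet into two integers, one for each end, so that cell $i$ receives exactly $|A_i^\circ|$ for all $i$. These integers differ from half the degree of the packet by less than $r\nu_0$, so they are nonnegative. Realize each division by whole points and at most one \emph{shared} point. Let $\m_i$ be the list of whole points in cell $i$. A shared point of multiplicity $\mu$ on the edge $\{i,k\}$ comes with a decomposition $\nu(\mu)=\nu_i+\nu_k$.

\smallskip
\noindent\textsf{Step 2: A shared point.} Write $f=\sum c_a\tau^{\phi(a)}x^a$, and place the whole points as in \eqref{eq.cut}. Put the shared point at $\tau^{-(1-\sigma)\xi_i-\sigma\xi_k}$, where $0<\sigma<1$. Its conditions are
\[
\sum_{a\in A}c_a\,\tau^{(\phi-(1-\sigma)\phi_i-\sigma\phi_k)(a)}\,p(a)=0\qquad\text{for all polynomials $p$ with }\deg p<\mu .
\]
Let $v=\phi_k-\phi_i$. The exponent of $\tau$ is at least $w=\max(-\sigma v,(1-\sigma)v)$, with equality exactly on $A_i^\circ\cup A_k^\circ$. Order the lattice hyperplanes $v=\text{const}$ by $w$. If $p$ vanishes on all those with $w<w_0$, it gives the limit condition $\sum c_ap(a)=0$, where the sum is over the $a\in A_i^\circ\cup A_k^\circ$ with $w(a)=w_0$.

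Take a cube $S$ of side $\asymp d$ centered on the common facet, at distance $\asymp d$ from the other facets of the two cells. Only $O(m)=o(d)$ points of each line in $S$ are missing from $A$. So a polynomial of degree less than $\mu$ that vanishes at the points of $A\cap S$ in one of the first $\mu+1$ hyperplanes vanishes on that hyperplane. It follows that the limit conditions just found have rank $\nu(\mu)$, even when restricted to the coefficients in $S$. Hence they are all the limit conditions. They involve only the two cells, and only exponents within distance $O(m)$ of the hyperplane of their common facet.

Call $B\subset A\cap S$ a \emph{pivot set} if the square submatrix of these conditions with columns $B$ is invertible. If there are no ties, a pivot set has $\binom{\mu-h+n}{n}$ elements in the $h$-th hyperplane, for $1\le h\le\mu$. So it lies in cell $i$ for $\sigma$ near $0$, and in cell $k$ for $\sigma$ near $1$. At a value of $\sigma$ with ties, the pivot sets for slightly smaller and slightly larger $\sigma$ remain pivot sets, and one can pass between them by exchanging one element at a time. Thus for some $\sigma$ there is a pivot set with $\nu_i$ elements in cell $i$ and $\nu_k$ in cell $k$. Fix this $\sigma$.

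\smallskip
\noindent\textsf{Step 3: Separating the cells.} Let $V\subset\bigoplus V_{A_i^\circ}$ be defined by the limit conditions of all the shared points. The pivot set of one shared point is not involved in the limit conditions of any other. So the complement of the union of the pivot sets is a base of $V$, of sizes $\deg\m_i$. Let $(A_i)$ be the base given by Lemma \ref{lem.split}. If each $\m_i$ kills $A_i$, then the limit of the whole system has no nonzero solution, and $\m$ kills $A$.

The conditions of a shared point have rank at most $m$ on the coefficients along any line, and this persists in the limit. The columns outside a base of $V$ are independent, so each line contains at most $rm$ points of $A\setminus\bigcup A_i$. Hence $A_i$ fills $tQ_i$.
\end{proof}

Let $\Delta=\{a\in\RR^n_{\ge0}:|a|\le1\}$, where $|a|=\sum a_l$. A \emph{prism} is a polytope equivalent, by an affine automorphism of $\ZZ^N$, to $\{(u,a):a\in\Delta,\ 0\le u\le h(a)\}$, where $h$ is integral affine and $h\ge1$ on $\Delta$.

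\begin{lemma}\label{lem.prisms}
The $(N+1)$-fold dilate of a unimodular $N$-simplex can be divided into prisms by two successive regular subdivisions.
\end{lemma}

\begin{proof}
Write it as $\{v\in\RR_{\ge0}^{N+1}:v_0+\dots+v_N=N+1\}$. Subdivide it according to which of the sums $\sum_{l=1}^i(v_l-1)$, $0\le i\le N$, is largest. Cyclic permutation of the coordinates permutes the cells transitively, and the cell for $i=0$ is
\[
\{v_1,\dots,v_N\ge0:\ v_1+\dots+v_i\le i\ \text{ for }1\le i\le N\}.
\]
Over its projection to the first $n$ coordinates it is given by $0\le v_N\le N-(v_1+\dots+v_n)$, and this upper bound is at least $1$. The hyperplanes $v_i+\dots+v_k\in\ZZ$, for $1\le i\le k\le n$, cut the projection into alcoves of type $A_n$, which are unimodular simplices.
\end{proof}

\begin{proposition}\label{prop.prism}
If $Q$ is a prism and $(A,\m)$ is admissible for $tQ$, then $\m$ kills $A$.
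\end{proposition}

\begin{proof}
In each step we replace $A$ by a set that it suffices to kill with the remaining points. Its size always equals their degree.

\smallskip
\noindent\textsf{Step 1: Using the unmarked points.} Define $\ell\asymp\beta d$ by requiring $\ell\vol(t\Delta)$ to be the degree of the marked points. The unmarked points have degree $\vol(tQ\cap\{u\ge\ell\})+O(md^n)$. Compress $A$ in the $u$-direction. It then lies between the lattice points of two convex bodies within distance $O(m)$ of $tQ$.

By Lemma \ref{lem.approx} with $\rho\asymp\eps^{-2}$, the unmarked points kill $A\cap\{u>\ell+C\eps^2d\}$ and are independent on $A\cap\{u\ge\ell-C\eps^2d\}$, for some constant $C$. Apply Lemma \ref{lem.remove} to $-u$, and compress in the other $n$ directions. Since $\eps^2d=o(\ell/K)$, we obtain, for some constant $b$,
\begin{equation}\label{eq.straight}
[0,(1-\tfrac1K)\ell)\times\{|a|\le t-b\}\ \subset\ A\ \subset\ [0,(1+\tfrac1K)\ell)\times\{|a|\le t+b\}
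\end{equation}
as subsets of $\NN^N$. Only the marked points remain.

\smallskip
\noindent\textsf{Step 2: Merging rows.} Let $k$ be the least multiple of $\kappa$ with $t/k\le KM$. Since $M\le m$, we have $k\ge\eps^{-3}$. Choose the integer $D$ so that $\zeta=t-k(D+1)$ lies in $[(n-2)k/2,\,nk/2)$. Then $(1-\eps)KM\le D\le KM$. Put $k_1=k/\kappa$ and $k_2=\dots=k_n=k$.

For $l=1,\dots,n$ in turn, apply the automorphism $(u,a_l)\mapsto(k_lu+a_l,u)$, compress in direction $l$, and compress in the $u$-direction. Suppose that a subset of $\NN^N$ is closed under $(u,a_l)\mapsto(u+1,a_l-k_l)$ whenever $a_l\ge k_l$. On such a set, the $l$-th operation concatenates the rows that have the same $\lfloor a_l/k_l\rfloor$ and the same other coordinates. It preserves the closure properties for the later indices. To give the bounding sets in \eqref{eq.straight} these properties, replace their row lengths by $\lfloor(1\mp2/K)\ell\rfloor-\sum\lfloor a_l/k_l\rfloor$. The inclusions remain true because $\kappa D=o(\ell/K)$.

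Put $w=w(a)=a_1+\kappa(a_2+\dots+a_n)$ and
\[
q^\pm(w)=\#\Big\{r\in\ZZ^n\cap\prod_l[0,k_l):\ |r|\le t\pm b-k_1w\Big\}.
\]
After the $n$ operations, the row of $A$ over $a\in\NN^n$ is an initial segment whose length lies between $(1-3/K)\ell q^-(w)$ and $(1+3/K)\ell q^+(w)$. Put
\[
q=k_1\cdots k_n,\qquad\Lambda_0=q\ell,\qquad w_0=\kappa(D+1)-1,\qquad\mathcal J=\{a\in\NN^n:w(a)\le w_0\}.
\]
Then $q^-(w)=q$ for $w\le w_0-n\kappa$, and $q^+(w)=0$ for $w>w_0+n\kappa$. We claim that
\begin{equation}\label{eq.gap}
q^-(w_0)-q^+(w_0+1)\ge\delta q/\kappa\qquad\text{for a constant }\delta>0 .
\end{equation}
The left side counts the $r$ with $\zeta+b<|r|\le\zeta+k_1-b$. For a positive proportion of the tuples $(r_3,\dots,r_n)$, the number $\zeta'=\zeta-r_3-\dots-r_n$ lies in $[0,k)$. For such a tuple, take any $r_1\le k_1/2$ if $\zeta'\le k/2$, and any $r_1\ge k_1/2$ otherwise. There are then at least $k_1/2-O(1)$ choices for $r_2$. This proves \eqref{eq.gap}.

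\smallskip
\noindent\textsf{Step 3: Removing the two ends.} By \eqref{eq.gap}, there is an interval $[u_0,u_3]\subset[0,\Lambda_0]$ of length at least $\delta\Lambda_0/(2\kappa)$ over which every slice $u=\text{const}$ of $A$ is exactly $\mathcal J$. Let $u_1<u_2$ divide it into thirds. Let $v$ be the volume of the real simplex $\{a\ge0,\ w(a)\le w_0\}$. Choose disjoint sublists of $\m$ whose degrees are within $\nu(2M)$ of $u_1v$ and of $(\Lambda_0-u_2)v$.

The set $A$ lies between two products of an interval of length $(1+O(1/K))\Lambda_0$ with a simplex of volume $(1+O(1/D))v$. These simplices contain cubes of side $\asymp KM$. So Lemma \ref{lem.approx} applies to the two ends of $A$, with multiplicities at most $2M$ and $\rho\asymp\sqrt K$. Apply Lemma \ref{lem.remove} to $u$ with the first sublist and to $-u$ with the second. This removes the part $u<u_1$ and the part $u>u_2$, each with an uncertainty $O(\Lambda_0/\sqrt K)$ in $u$. Put $\Lambda_1=u_2-u_1$. After compression in the $u$-direction,
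\[
[0,(1-\eta)\Lambda_1)\times\mathcal J\ \subset\ A\ \subset\ [0,(1+\eta)\Lambda_1)\times\mathcal J,\qquad\eta=O(\kappa/\sqrt K)=O(\kappa^{-5}).
\]
Since $k\ge\eps^{-3}$, we have $\Lambda_1\ge d$.

\smallskip
\noindent\textsf{Step 4: Passing to the curve.} Name the variables $x,z,y_2,\dots,y_n$, and let $C=\{P(x,z)=0\}$ be the curve of Section \ref{sec.curve}. Near a general point of $C$, use $x$ and $y_1=P$ as coordinates and rescale $y_1$. Then $V_A$ degenerates to $U=\bigoplus y^jW_j$, where $W_j$ consists of the restrictions to $C$ of the $f\in\CC[x,z]$ with $fP^{j_1}y_2^{j_2}\cdots y_n^{j_n}\in V_A$.

Since $P$ has degree $\kappa$ in $z$, we have $W_j=0$ for $|j|>D$. For $|j|\le D$, the space $W_j$ contains all $x^iz^h$ with $h<\kappa$ and $i<(1-\eta)\Lambda_1-\kappa'D$. Its elements have pole order less than $\kappa(1+\eta)\Lambda_1+\kappa\kappa'(D+1)$. Thus $U$ has length $\Lambda=\kappa\Lambda_1$ up to $O(\kappa^{-5})$, and $K^2M\le\Lambda\le d^{N+1}$. Proposition \ref{prop.large} completes the proof.
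\end{proof}

For an integer $e\ge1$, let $Q^e=\{(u,a)\in\RR^N_{\ge0}:u/e+|a|\le1\}$.

\begin{theorem}\label{thm.simplex}
Fix $e$, and let $t\asymp d$ be sufficiently large. Suppose that $A$ fills $tQ^e$, that $\deg\m=|A|$, and that all $m_i\le\eps^4d$. If the entries $m_i\ge\eps^{-4}$ contribute at least half of $\deg\m$, then $\m$ kills $A$.
\end{theorem}

\begin{proof}
The integers in $[\eps^{-4},d]$ are covered by $O(\omega/\eps)$ intervals $[M,(1+\eps)M]$. One of them contains entries of total degree at least a constant times $\eps d^N/\omega$. We can therefore mark a sublist so that $(A,\m)$ is admissible. The hyperplanes $u=i(1-|a|)$, $0<i<e$, cut $Q^e$ into unimodular simplices. Apply Lemma \ref{lem.cut} to this subdivision, and then, with $t/(N+1)$ in place of $t$, to those of Lemma \ref{lem.prisms}. Conclude by Proposition \ref{prop.prism}.
\end{proof}

\section{Hilbert Functions and Waldschmidt Constants of General Fat Points}\label{sec.main}

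In this section we remove the restriction on small multiplicities and prove the Main Result. We use \cite[Theorem 1.1]{AH00} in the following form: for fixed $\mu$, general points of multiplicity $\mu$ in $\PP^N$ satisfy \eqref{eq.expected} in all degrees beyond a bound depending only on $\mu$ and $N$.

\begin{lemma}\label{lem.collide}
For each $\mu\ge1$ there is an integer $\mu'$, with $\mu<\mu'=O(\mu^N)$ and $\nu(\mu)\mid\nu(\mu')$, that has the following property. Let $\m'$ be obtained from $\m$ by replacing $\nu(\mu')/\nu(\mu)$ entries $\mu$ by one entry $\mu'$. Then $\m$ kills every space that $\m'$ kills.
\end{lemma}

\begin{proof}
If $\mu'$ is a multiple of $N!\,\nu(\mu)$, then $\nu(\mu)\mid\nu(\mu')$. We choose such a $\mu'$ so that $\nu(\mu')/\nu(\mu)$ points of multiplicity $\mu$ kill the polynomials of degree less than $\mu'$. For large $\mu$ we can take $\mu'=N!\,\nu(\mu)$, by Theorem \ref{thm.simplex} with $e=1$ and $t=d=\mu'-1\asymp\mu^N$. For the finitely many remaining $\mu$, we use \cite{AH00}.

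Place these points at $\tau$ times a general configuration in $\CC^N$. Their conditions can be solved for the Taylor coefficients of order less than $\mu'$. As $\tau\to0$, they tend to the vanishing of these coefficients, that is, to the conditions of one point of multiplicity $\mu'$.
\end{proof}

\begin{theorem}\label{thm.main}
Let $X$ be a smooth complex projective variety of dimension $N\ge3$, let $L$ be ample, and let $c=50N(N+1)$. There is a constant $C$ such that general points of multiplicities $m_i\le m$ impose $\min\{h^0(X,dL),\deg\m\}$ independent conditions on $H^0(X,dL)$ whenever $d\ge Cm(\log2m)^c$.
\end{theorem}

\begin{proof}
If $C$ is large, then $d$ is large and $m\le d/(\log d)^c$. By \eqref{eq.param}, $\eps^{-4}=O(\omega^{48N(N+1)})$, so $m\le\eps^4d$.

Choose $q$ with $qL$ very ample. Let general sections $f_1,\dots,f_n$ of $qL$ cut out a smooth curve $Y$, and put $\delta=L\cdot Y$. At a point of $Y$ take local coordinates $(x,f_1,\dots,f_n)$. Order exponents $(u,a)$ by $|a|$, then lexicographically by $a$, then by $u$. Let $A$ be the set of least exponents of the sections of $dL$, so that $H^0(X,dL)$ degenerates to $V_A$.

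The leading coefficient of a section along $Y$, at $f^a$, is a section of $(d-q|a|)L|_Y$. Hence $u\le(d-q|a|)\delta$ on $A$. Conversely, if $d-q|a|$ exceeds a constant, all sections of this bundle extend to $X$. Multiplying them by $f^a$, we get every $u\le(d-q|a|)\delta-2g(Y)$. Thus, with $e=q\delta$ and $t=d/q$,
\[
(t-O(1))Q^e\cap\ZZ^N\subset A\subset tQ^e .
\]

If $\deg\m<|A|$, add simple points until equality holds. If $\deg\m>|A|$, discard points until $|A|\le\deg\m<|A|+\nu(m)$, and then enlarge $A$ to size $\deg\m$ by adding exponents in $\NN^N$ in increasing order of $u/e+|a|$. The displayed inclusions persist, for some $t\asymp d$. In either case it suffices to show that the new list kills the new set.

Apply Lemma \ref{lem.collide} to entries $\mu<\eps^{-4}$ for as long as possible. The entries created are $O(\eps^{-4N})\le\eps^4d$. When we stop, the entries less than $\eps^{-4}$ have total degree bounded by a power of $\log d$. Theorem \ref{thm.simplex} now applies.
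\end{proof}

From now on $X=\PP^N$ with $N\ge3$, and $Z=\sum m_iP_i$ has general support.

\begin{corollary}\label{cor.HF}
There is a constant $C'=C'(N)$ such that, if all $m_i\le m$ and $\deg Z\ge C'm^N(\log2m)^{cN}$, then \eqref{eq.expected} holds for all $d\ge0$. In this case
\[
\alpha(I_Z)=\min\left\{d:\binom{d+N}{N}>\deg Z\right\},\qquad\reg(I_Z)=1+\min\left\{d:\binom{d+N}{N}\ge\deg Z\right\}.
\]
\end{corollary}

\begin{proof}
Theorem \ref{thm.main} covers the degrees $d\ge d_1=\lceil Cm(\log2m)^c\rceil$. For large $C'$ we have $\deg Z\ge\binom{d_1+N}{N}$. So $I_Z$ vanishes in degree $d_1$, and hence in all lower degrees. The two formulas are read off from the Hilbert function.
\end{proof}

\begin{corollary}\label{cor.wald}
Put $\gamma=1/(2cN)$, and let $s$ be large in terms of $N$. If $m/2\le m_i\le m$ for $1\le i\le s$, where $m$ is arbitrary, then
\[
\big(1-\exp(-s^\gamma)\big)\Big(\sum m_i^N\Big)^{1/N}\ \le\ \ahat(I_Z)\ \le\ \Big(\sum m_i^N\Big)^{1/N}.
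\]
\end{corollary}

\begin{proof}
The upper bound follows by counting conditions. Put $\mu=\lceil\exp(2s^\gamma)\rceil$ and $\mu_i=\lceil\mu m_i/m\rceil$. Let $d$ be least with $\binom{d+N}{N}\ge\sum\nu(\mu_i)$. Then $(d+1)^N=(1+O(1/\mu))\sum\mu_i^N$, and $d\ge C\mu(\log2\mu)^c$ for large $s$. By Theorem \ref{thm.main}, the ideal of $\sum\mu_iP_i$ is $(d+1)$-regular. So $(d+1)H-\sum\mu_iE_i$ is nef on the blow-up of the points, where $H$ is the hyperplane class and the $E_i$ are the exceptional divisors.

Intersecting its $n$-th power with the effective class $\alpha(I_Z^{(k)})H-k\sum m_iE_i$ gives
\[
\frac{\alpha(I_Z^{(k)})}{k}\ \ge\ \frac{\sum m_i\mu_i^n}{(d+1)^n}\ \ge\ (1-O(1/\mu))\Big(\sum m_i^N\Big)^{1/N}.
\]
Only one open condition on the points was used.
\end{proof}

\begin{corollary}\label{cor.froberg}
Let $\ell_1,\dots,\ell_s\in R$ be general linear forms, and let all $e_i\ge e$, where $e$ is large in terms of $N$. For $d\le e+e/(\log e)^{c+1}$,
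\[
\dim\big(R/(\ell_1^{e_1},\dots,\ell_s^{e_s})\big)_d=\max\Big\{0,\ \binom{d+N}{N}-\sum_{e_i\le d}\binom{d-e_i+N}{N}\Big\}.
\]
\end{corollary}

\begin{proof}
By the duality of Emsalem and Iarrobino \cite{EI}, the left side is $\dim(I_Z)_d$, where $Z$ has multiplicity $d-e_i+1$ at the point dual to $\ell_i$ for each $e_i\le d$. Apply Theorem \ref{thm.main}.
\end{proof}

\begin{remark}
We have not proved Conjecture \ref{conj.linear} itself. Logarithms enter through the number of operations in Theorem \ref{thm.sorting} and through the choice of the marked points, and we have not tried to optimize $c$. The hypothesis $N\ge3$ is needed for \eqref{eq.gap}, so the argument does not cover surfaces.
\end{remark}

\end{document}
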